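\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\epsi}{\varepsilon}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}

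\title[Almost linear growth for the Camassa--Holm equation]{Lipschitz stability with almost linear growth in time for the Camassa--Holm equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that any two conservative solutions of the Camassa--Holm equation with $H^1$ initial data, periodic or on the line, satisfy
$\norm{u(t)-\tilde u(t)}_{L^2}\le C(1+M|t|)\log^3(2+M|t|)\,\norm{u_0-\tilde u_0}_{H^1}$
for all times. Here $C$ is an absolute constant and $M$ bounds the $H^1$ norms of the data on unit intervals. There is no sign, smallness or smoothness assumption, and wave breaking is allowed. The growth in time is optimal up to the logarithm. As a consequence, the periodic phase space carries a metric, which induces the usual topology, in which the Lipschitz constant of the flow grows almost linearly rather than exponentially.
\end{abstract}
\maketitle

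\section{Introduction}

The Camassa--Holm (CH) equation \cite{CH}
\begin{equation}\label{eq:CH}
u_t-u_{xxt}+3uu_x-2u_xu_{xx}-uu_{xxx}=0
\end{equation}
has a unique global conservative solution for all initial data in $H^1$, see \cite{BC,HR,HRper,BCZ}. In this paper we determine, up to a logarithm, how fast two such solutions can move apart. The space variable ranges over $\X$, which is either the line or a circle $\R/\ell\Z$.

A first indication comes from the peakons $u^c(t,x)=ce^{-|x-ct|}$. Two of them with nearby speeds drift apart linearly in time, so no Lipschitz constant can be smaller than a multiple of $|t|$. There are reasons to expect much worse behavior. Near the crest of a peakon the characteristics approach each other, or separate, exponentially fast, and solutions of the linearized equation grow exponentially in $H^1$, see \cite{NP,MP}. Furthermore, smooth solutions may break in finite time. Energy can then concentrate on a null set, and at such times the solution map is not even continuous in $H^1$.

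For this reason stability has been measured in metrics tailored to the equation. Bressan and Fonte \cite{BF} used an optimal transport distance. Grunert, Holden, and Raynaud \cite{GHR} constructed a metric on the set $\D$ of pairs $(u,\mu)$, where $\mu$ is the energy measure, and proved that the periodic flow is Lipschitz continuous on sets of bounded energy. They treated the line in \cite{GHRline}, and a metric of Wasserstein type was found by Carrillo, Grunert, and Holden \cite{CGH}. All these estimates rest on Gronwall's lemma, and their constants grow at least exponentially in time. An initial error $\epsi$ is thus controlled only for times of order $\log(1/\epsi)$.

Better control is known near special solutions, such as peakons \cite{CS} and smooth solitons \cite{CLLW}. The flow has also been integrated on several classes of data, see \cite{CM,Eck}. Integrability does not by itself give a uniform bound, however. The pendulum $\ddot x=-\sin x$ is integrable, yet the Lipschitz constant of its flow is at least $e^{|t|}$ on any neighborhood of the unstable equilibrium. To our knowledge, no subexponential Lipschitz estimate for general data has been available for \eqref{eq:CH}.

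Introduce
\begin{equation}\label{eq:omega}
\omega(t)=(1+|t|)\big(1+\log(1+|t|)\big)^3 .
\end{equation}
Our main result, Theorem \ref{th:main}, is that any two conservative solutions satisfy
\begin{equation}\label{eq:intro}
\norm{u(t)-\tilde u(t)}_{L^2(\X)}\le C\,\omega(Mt)\,\norm{u_0-\tilde u_0}_{H^1(\X)},\qquad t\in\R,
\end{equation}
where $M$ bounds the $H^1$ norms of $u_0$ and $\tilde u_0$ on intervals of length one. The constant $C$ is absolute. In particular, it depends neither on the period nor on the total energy. An error $\epsi$ therefore remains small for times up to almost $1/\epsi$, however often the waves break. From \eqref{eq:intro} we obtain a metric on $\D$ in which the flow has Lipschitz constant $\omega(t)$ (Theorem \ref{th:metric}). It lies between the $L^2$ and $H^1$ distances, and on sets of bounded energy it gives the same topology as the metric of \cite{GHR} (Proposition \ref{prop:top}). We do not know whether the logarithm can be removed.

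Let us outline the proof. By results of Grunert, Holden, and Raynaud \cite{GHR2,GHR3}, conservative solutions are limits of smooth solutions of the two-component CH system. It is therefore enough to bound the flow linearized about a smooth solution, provided that the bound involves only $M$. The kernel of the linearized flow is a contour integral, around the spectrum of the Lax operator, of derivatives of $k\Gamma_+^2$ (Proposition \ref{prop:formula}). Here $k$ is the spectral parameter, and $\Gamma_+$ is a product of two Weyl solutions, taken at $(t,x)$ and at $(0,y)$. The function $\Gamma_+$ may be exponentially large. It has a companion $\Gamma_-$ such that $\Gamma_+\Gamma_-$ is under control and $\Gamma_+-\Gamma_-$ is holomorphic across the spectrum. Where $\Gamma_+$ is large we may thus trade it for $\Gamma_-$, at a cost which is concentrated near the nodal line of the harmonic function $h=\log|\Gamma_+/\Gamma_-|$. The central step, Proposition \ref{prop:key}, is a bound for $\nabla h$ near this line which is at most linear in $t$ and requires no information about the spectrum. A Schur test then completes the argument (Section \ref{sec:L2}).

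Several ingredients have predecessors. Squared eigenfunctions are the classical tool for linearized integrable equations, see \cite{CGI,CLLW} for the CH equation. Our Lax operator is a version of the one in \cite{EK}, and the Lax pair was studied along characteristics in \cite{EG}. Lemma \ref{lem:causal} is an analogue of the $QR$ description of the Toda flow by Symes \cite{Sy}. Nonanalytic cutoffs in contour integrals appear in the $\bar\partial$ steepest descent method \cite{MM}. Finally, Section \ref{sec:nodal} is modeled on de Branges' proof of his ordering theorem \cite{dB}, made quantitative in the spirit of the two-phase monotonicity formula of \cite{ACF}.

We write $A\lesssim B$ if $A\le CB$ for an absolute constant $C$, and $A\approx B$ if $A\lesssim B\lesssim A$. The open upper half-plane is denoted by $\C_+$.

\section{Regular solutions and the Lax operator}\label{sec:lax}

The two-component CH system reads
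\begin{equation}\label{eq:2CH}
m_t+um_x+2u_xm+\rho\rho_x=0,\qquad \rho_t+(u\rho)_x=0,\qquad m=u-u_{xx}.
\end{equation}
For $\rho=0$ it reduces to \eqref{eq:CH}. Functions on a circle will be regarded as periodic functions on $\R$.

\begin{definition}
The data $(u_0,\rho_0)$ are called regular if $\inf\rho_0>0$ and there is a constant $\rho_\infty$ such that $u_0$ and $\rho_0-\rho_\infty$ belong to $H^n(\X)$ for all $n$. We set
\[
M(u_0,\rho_0)=\sup_{r\in\R}\big(\norm{u_0}_{H^1(r,r+1)}+\norm{\rho_0}_{L^2(r,r+1)}\big).
\]
\end{definition}

The following facts are proved in \cite{GY,GHR2} for the line and in \cite{GHR3} for the circle. Negative times are covered by the symmetry $(t,u)\mapsto(-t,-u)$.

\begin{theorem}\label{th:known}
\textup{(i)} For regular data, \eqref{eq:2CH} has a unique smooth solution, defined for all $t\in\R$. It is regular at each time, and all its derivatives are bounded on bounded time intervals.

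\textup{(ii)} Let $(u^n,\rho^n)$ be the solutions with regular data $(u^n_0,1/n)$, where $u_0^n\to u_0$ in $H^1(\X)$. Then $u^n(t)\to u(t)$ in $L^\infty$ for each $t$, where $u$ is the conservative solution of \eqref{eq:CH} with initial value $u_0$ and initial energy measure $(u_0^2+u_{0,x}^2)\,dx$.
\end{theorem}

We fix a regular solution. The Lax pair of \eqref{eq:2CH}, see \cite{CI}, is
\begin{equation}\label{eq:lax}
\psi_{xx}=q\psi,\qquad \psi_t=\beta\psi_x-\tfrac12\beta_x\psi,
\end{equation}
where $k\in\C\setminus\{0\}$ and
\[
q=\frac14-\frac mk-\frac{\rho^2}{k^2},\qquad \beta=-\frac k2-u .
\]
Its compatibility condition,
\begin{equation}\label{eq:compat}
q_t=\beta q_x+2\beta_xq-\tfrac12\beta_{xxx},
\end{equation}
follows from \eqref{eq:2CH}. Hence the values of $\psi$ and $\psi_x$ at one point determine a solution of \eqref{eq:lax} on $\R^2$. Along characteristics, the vector $Y=(\psi,k\psi_x)$ satisfies
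\begin{equation}\label{eq:Y}
(\partial_t+u\partial_x)Y=\frac12\begin{pmatrix}u_x&-1\\ \rho^2+ku-\frac14k^2&-u_x\end{pmatrix}Y .
\end{equation}

Also in the periodic case we work in $\HH=H^1(\R)\oplus L^2(\R)$, with the norm
\[
\norm{\Phi}^2=\int_\R\fn(\Phi)\,dx,\qquad \fn(\Phi)=|\partial_x\Phi_1|^2+\tfrac14|\Phi_1|^2+|\Phi_2|^2 .
\]
The unit vector $e_y=(e^{-|\cdot-y|/2},0)$ satisfies $\ip{\Phi}{e_y}=\Phi_1(y)$. Define
\[
L(t)\Phi=\big((\tfrac14-\partial_x^2)^{-1}(m\Phi_1+\rho\Phi_2),\ \rho\Phi_1\big),
\]
and let $U(t)$, with $U(0)=I$, be the propagator of the system
\begin{equation}\label{eq:U}
\begin{aligned}
(\partial_t+u\partial_x)\Phi_1&=\tfrac12u_x\Phi_1-\tfrac12\partial_x(L(t)\Phi)_1,\\
(\partial_t+u\partial_x)\Phi_2&=-\tfrac12u_x\Phi_2-\tfrac12\rho\,\partial_x\Phi_1 .
\end{aligned}
\end{equation}
The right-hand side is a bounded operator on $H^{n+1}\oplus H^n$ for every $n\ge0$. Thus $U(t)$ is well-defined and invertible on these spaces.

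\begin{lemma}\label{lem:lax}
The operator $L(t)$ is self-adjoint, $U(t)$ is unitary, $L(t)U(t)=U(t)L(0)$, and $\norm{L(0)}\lesssim M(u_0,\rho_0)$.
\end{lemma}

\begin{proof}
All operators are real, so it suffices to consider real vectors. We have
\[
\ip{L\Phi}{\tilde\Phi}=\int\big(m\Phi_1\tilde\Phi_1+\rho\Phi_2\tilde\Phi_1+\rho\Phi_1\tilde\Phi_2\big)\,dx,
\]
which is symmetric. The norm bound follows from $\int m\Phi_1^2=\int(u\Phi_1^2+2u_x\Phi_1\partial_x\Phi_1)$ and the Sobolev inequality on unit intervals.

Let $\Phi$ be a smooth solution of \eqref{eq:U} and put $\Xi=m\Phi_1+\rho\Phi_2$. Integration by parts gives
\[
\frac12\frac d{dt}\norm\Phi^2=\frac14\int m_x\Phi_1^2+\frac12\int\Xi\,\partial_x\Phi_1-\frac12\int\rho\Phi_2\,\partial_x\Phi_1=0 .
\]
When we differentiate $\ip{L\Phi}\Phi$ by means of \eqref{eq:2CH} and \eqref{eq:U}, the terms with a factor $u$ or $u_x$ add up to the integral of $-\partial_x\big(u(m\Phi_1^2+2\rho\Phi_1\Phi_2)\big)$. What remains is
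\[
-\int\rho\rho_x\Phi_1^2-\int\Xi\,\partial_x(\tfrac14-\partial_x^2)^{-1}\Xi-\int\rho^2\Phi_1\partial_x\Phi_1=0 .
\]
Hence $U(t)^*L(t)U(t)=L(0)$.
\end{proof}

The scaling $(u,\rho)(t,x)\mapsto\lambda(u,\rho)(\lambda t,x)$ preserves \eqref{eq:2CH} and multiplies $L(0)$ by $\lambda$. Up to and including Proposition \ref{prop:kernel} we assume that
\begin{equation}\label{eq:normal}
\norm{L(0)}\le1 .
\end{equation}
For $k\notin[-1,1]$ put $d(k)=\dist(k,[-1,1])$, $R_t(k)=(k-L(t))^{-1}$, and
\begin{equation}\label{eq:g}
g(t,x,k)=\ip{R_t(k)e_x}{e_x}=\int_{-1}^1\frac{d\sigma_{t,x}(\lambda)}{k-\lambda},
\end{equation}
where $\sigma_{t,x}$ is a probability measure. With $\Phi=R_t(k)e_x$ we have $g=\ip{\Phi}{(k-L(t))\Phi}$, and therefore
\begin{equation}\label{eq:glow}
|g(t,x,k)|\ge d(k)\norm{R_t(k)e_x}^2\ge\frac{d(k)}{(1+|k|)^2}.
\end{equation}

\begin{lemma}\label{lem:weyl}
For $k\notin[-1,1]$ there are unique solutions $\psi_\pm$ of \eqref{eq:lax} with $\psi_\pm(0,0)=1$ which belong to $H^1$ near $x=\pm\infty$ at all times. They are holomorphic in $k$ and have no zeros, and their Wronskian $W=\psi_+\psi_{-,x}-\psi_{+,x}\psi_-$ is nonzero and independent of $(t,x)$. With $\Psi_\pm=(\psi_\pm,\rho\psi_\pm/k)$ we have
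\begin{equation}\label{eq:green}
R_t(k)e_y=\frac{\psi_\mp(t,y)}{kW}\,\Psi_\pm(t,\cdot)\quad\text{on }\{x:\pm(x-y)\ge0\}.
\end{equation}
In particular, $g=\psi_+\psi_-/(kW)$. The functions $n_\pm=\mp k\psi_{\pm,x}/\psi_\pm$ map $\C_+$ into $\C_+$.
\end{lemma}

\begin{proof}
The vector $\Phi=R_t(k)e_y$ satisfies $\Phi_2=\rho\Phi_1/k$ and $k(q-\partial_x^2)\Phi_1=\delta_y$, and $\Phi_1(y)\ne0$ by \eqref{eq:glow}. For $t=y=0$, the restrictions of $\Phi_1/\Phi_1(0)$ to the two half-lines define $\psi_\pm(0,\cdot)$. The coefficients of \eqref{eq:Y} are bounded and the characteristic flow is bi-Lipschitz, so $\psi_\pm$ remains in $H^1$ near $\pm\infty$. Two solutions with this property have an integrable, hence vanishing, Wronskian. Uniqueness and \eqref{eq:green} follow, and there are no zeros because $g\neq0$. Finally,
\[
n_-|\psi_-|^2=\int_{-\infty}^x\Big(k\big(|\psi_{-,x}|^2+\tfrac14|\psi_-|^2\big)-m|\psi_-|^2-\frac{\rho^2}k|\psi_-|^2\Big)
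\]
has positive imaginary part for $k\in\C_+$, and $n_+$ is treated in the same way.
\end{proof}

The vector $kR_t(k)e_x$ is holomorphic at $k=\infty$, with value $e_x$. Thus, for fixed $(t,x)$ and $k\to\infty$,
\begin{equation}\label{eq:asym}
\frac{\psi_\pm(t,y)}{\psi_\pm(t,x)}=e^{-|x-y|/2}+O(k^{-1}),\qquad kg=1+O(k^{-1}),\qquad \frac{n_\pm}k=\frac12+O(k^{-1}).
\end{equation}
The first relation holds in $H^1$ of the half-line $\pm(y-x)>0$. By \eqref{eq:lax} it also holds in $H^2$, which gives the last one.

We now fix the time $t$ and write
\[
\tau=5+|t|,\qquad L=L(0),\qquad R=R_0 .
\]

\begin{definition}
Let $\xi(x)$ be the position at time $0$ of the characteristic through $(t,x)$. For $x,y\in\R$ we define $g_1(k)=g(t,x,k)$, $g_0(k)=g(0,y,k)$, and
\begin{gather*}
\Gamma_\pm(k)=\frac{\psi_\pm(t,x)\psi_\mp(0,y)}{kW},\qquad G(k)=\ip{U(t)R(k)e_y}{e_x},\\
E=\Gamma_+-\Gamma_-,\qquad h=\log|\Gamma_+/\Gamma_-| .
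\end{gather*}
\end{definition}

The function $h$ is harmonic off $[-1,1]$ and satisfies $h(\bar k)=h(k)$. Moreover,
\begin{equation}\label{eq:prod}
\Gamma_+\Gamma_-=g_0g_1,\qquad |\Gamma_\pm|^2=|g_0g_1|\,e^{\pm h}.
\end{equation}
Note that $kE$ is the value at $(0,y)$ of the solution of \eqref{eq:lax} with $\psi=0$ and $\psi_x=1$ at $(t,x)$. Hence $E$ and its derivatives in $x$ and $y$ are holomorphic in $\C\setminus\{0\}$.

\begin{lemma}\label{lem:causal}
For $y\le\xi(x)$ we have
\begin{align}
\big(U(t)e^{t(k-L)/4}R(k)e_y\big)_1(x)&=\Gamma_+(k),\label{eq:causal1}\\
\big(e^{t(k-L)/4}R(k)U(t)^{-1}e_x\big)(y)&=\big(\Gamma_+(k),\ \rho_0(y)\Gamma_+(k)/k\big).\label{eq:causal2}
\end{align}
Consequently, $\Gamma_+-G$ is an entire function of $k$, and
\begin{align}
|\Gamma_+(k)-G(k)|&\le e^{C\tau}&&\text{for }|k|\le1000,\label{eq:type}\\
h(k)&\le C\big(\tau+\log^+(1/d(k))\big)&&\text{for }|k|\le4 .\label{eq:rough}
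\end{align}
\end{lemma}

\begin{proof}
The function $\Phi(s)=U(s)e^{s(k-L)/4}R(k)e_y$ solves \eqref{eq:U} with $\frac14(k-L(s))\Phi$ added to the right-hand side. The only nonlocal term of this system is
\[
-\tfrac12(\partial_x+\tfrac12)(L(s)\Phi)_1(x)=-\frac12\int_x^\infty e^{(x-x')/2}(m\Phi_1+\rho\Phi_2)(x')\,dx' .
\]
The system is therefore closed on the region to the right of any characteristic. In Lagrangian coordinates it is a linear ordinary differential equation in $H^1\oplus L^2$ of a half-line, so its solutions there are unique. For $\Phi=\Psi_+$ we have $m\Phi_1+\rho\Phi_2=k(\frac14-\partial_x^2)\psi_+$, and the nonlocal term equals $-\frac k2(\partial_x+\frac12)\psi_+$. By \eqref{eq:2CH} and \eqref{eq:lax}, $\Psi_+$ is then a solution. Hence the identity $\Phi(s)=(kW)^{-1}\psi_-(0,y)\Psi_+(s)$, which holds on $[y,\infty)$ for $s=0$, persists to the right of the characteristic through $(0,y)$. This proves \eqref{eq:causal1}.

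For \eqref{eq:causal2} we take $\Phi(s)=U(s)e^{(t-s)(k-L)/4}R(k)U(t)^{-1}e_x$, so that $\Phi(t)=R_t(k)e_x$. Now $\frac14(k-L(s))\Phi$ is subtracted, the nonlocal term is an integral over $(-\infty,x)$, and $\Psi_-$ is a solution. We argue as before, from $s=t$ to $s=0$.

Finally,
\begin{equation}\label{eq:duhamel}
e^{t(k-L)/4}R(k)=R(k)+\int_0^{t/4}e^{s(k-L)}\,ds .
\end{equation}
This shows that $\Gamma_+-G$ is entire and gives \eqref{eq:type}. The bound \eqref{eq:rough} follows from $|G|\le1/d$, \eqref{eq:glow}, and \eqref{eq:prod}.
\end{proof}

\section{The linearized flow}

Suppose that the regular data depend affinely on a parameter $\theta$, with $\rho_\infty$ fixed. By the standard local theory, the solution depends continuously on $\theta$ in every Sobolev norm. Its difference quotients solve linear transport systems with smooth coefficients, so they converge in every Sobolev norm as well. We denote $\partial_\theta$ by a dot and write $v=\dot u$.

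Let $Q$ be the square $|\re k|\le2$, $|\im k|\le2$, and introduce the operators
\[
D_1=1,\qquad D_2=\partial_y,\qquad D_3=\rho_0(y)/k .
\]

\begin{proposition}\label{prop:formula}
We have
\begin{equation}\label{eq:formula}
v(t,x)=\int_\R\big(K_1(x,y)v_0(y)+K_2(x,y)v_0'(y)+2K_3(x,y)\dot\rho_0(y)\big)\,dy,
\end{equation}
where
\[
K_j(x,y)=\mp\frac1{4\pi i}\oint_{\partial Q}\partial_xD_j(k\Gamma_\pm^2)\,dk\qquad\text{for }\pm(\xi(x)-y)>0 .
\]
\end{proposition}

\begin{proof}
The product $\Pi=\psi\tilde\psi$ of two solutions of \eqref{eq:lax} satisfies
\[
\Pi_t=\beta\Pi_x-\beta_x\Pi,\qquad \Pi_{xx}=2q\Pi+2\psi_x\tilde\psi_x,\qquad \Pi_{xxx}=4q\Pi_x+2q_x\Pi .
\]
From \eqref{eq:compat} we get $\dot q_t=\beta\dot q_x+2\beta_x\dot q-vq_x-2v_xq+\frac12v_{xxx}$. Hence
\[
(\Pi\dot q)_t=\partial_x\big(\beta\Pi\dot q-2q\Pi v+\tfrac12(\Pi v_{xx}-\Pi_xv_x+\Pi_{xx}v)\big).
\]
Since $-k\dot q=v-v_{xx}+2\rho\dot\rho/k$, this can be written as
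\begin{equation}\label{eq:cons}
(\Pi\dot q)_t+(u\Pi\dot q)_x=\partial_xJ[\psi,\tilde\psi],
\end{equation}
with the symmetric bilinear form
\[
J[\psi,\tilde\psi]=(\psi_x\tilde\psi_x-q\Pi)v+\tfrac12\Pi\,(v+2\rho\dot\rho/k)-\tfrac12\Pi_xv_x .
\]

Let $X(s)$ be the characteristic through $(t,x)$. Put $\alpha_\pm=\psi_\pm(t,x)$, $\alpha_\pm'=\psi_{\pm,x}(t,x)$, and
\[
Z(s,k)=\frac1{W^2}\Big(\alpha_+\alpha_+'\int_{-\infty}^{X(s)}(\psi_-^2\dot q)(s,y)\,dy-\alpha_-\alpha_-'\int_{X(s)}^\infty(\psi_+^2\dot q)(s,y)\,dy\Big).
\]
We claim that $\oint_{\partial Q}Z\,dk$ does not depend on $s$. The solutions
\[
\phi=\frac{\alpha_+\psi_--\alpha_-\psi_+}W,\qquad \tilde\phi=\frac{\alpha_+'\psi_--\alpha_-'\psi_+}W
\]
have the Cauchy data $(0,1)$ and $(-1,0)$ at $(t,x)$. By \eqref{eq:cons}, with $J$ evaluated at $(s,X(s))$,
\begin{equation}\label{eq:Zs}
\begin{aligned}
\partial_sZ&=\frac{\alpha_+\alpha_+'J[\psi_-,\psi_-]+\alpha_-\alpha_-'J[\psi_+,\psi_+]}{W^2}\\
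&=J[\phi,\tilde\phi]+\frac{\alpha_+\alpha_-'+\alpha_-\alpha_+'}W\cdot\frac{J[\psi_+,\psi_-]}W .
\end{aligned}
\end{equation}
By \eqref{eq:asym}, both factors of the last term are $O(k^{-1})$ at infinity, so this term has integral zero. Next, the vectors $Y=(\phi/k,\phi_x)$ and $\tilde Y=(\tilde\phi,k\tilde\phi_x)$ solve \eqref{eq:Y} along $X$ with data independent of $k$. They are thus entire in $k$. Therefore $J[\phi,\tilde\phi]$ is entire except for at most a simple pole at $k=0$, with residue
\[
v\,(\rho^2Y_1\tilde Y_1+Y_2\tilde Y_2)\big|_{k=0}.
\]
By \eqref{eq:2CH} and \eqref{eq:Y}, the derivative of the bracket along $X$ is $-u_x$ times the bracket. As it vanishes for $s=t$, it vanishes for all $s$. The claim follows.

By \eqref{eq:asym},
\[
Z(t,k)=\frac1{2k}\int_\R e^{-|x-y|}(v-v_{xx})(t,y)\,dy+O(k^{-2})=\frac{v(t,x)}k+O(k^{-2}).
\]
Thus $v(t,x)=\frac1{2\pi i}\oint_{\partial Q}Z(0,k)\,dk$. With $f=v_0-v_0''+2\rho_0\dot\rho_0/k$ we have
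\[
2Z(0,k)=\int_{\xi(x)}^\infty\partial_x(k\Gamma_-^2)f\,dy-\int_{-\infty}^{\xi(x)}\partial_x(k\Gamma_+^2)f\,dy .
\]
We integrate the terms with $v_0''$ by parts once. This gives \eqref{eq:formula}, apart from a boundary term at $y=\xi(x)$, which is $v_0'(\xi(x))$ times
\[
\partial_x(k\Gamma_+^2+k\Gamma_-^2)=\partial_x(kE^2)+2kg_0\,\partial_xg_1 .
\]
Here $\partial_x(kE^2)=2Y_1\tilde Y_1|_{s=0}$ is entire, and $kg_0\partial_xg_1=g_0g_1(n_--n_+)$ is $O(k^{-2})$ at infinity. Hence the boundary term has integral zero.
\end{proof}

\section{Estimates near the nodal line of $h$}\label{sec:nodal}

In this section $x$ and $y\le\xi(x)$ are fixed. For $p,k\in\C_+$ let
\[
b_p(k)=b_p(\bar k)=\frac{|k-\bar p|^2}{\im p\,\im k}\ge4 .
\]
The hyperbolic distance from $k$ to $p$ is at most $\log b_p(k)$. Hence, by the Schwarz--Pick lemma, every holomorphic map $f\colon\C_+\to\C_+$ satisfies
\begin{equation}\label{eq:pick}
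\frac{|f(k)|}{|f(p)|},\ \frac{\im f(k)}{\im f(p)}\in\big[b_p(k)^{-1},\,b_p(k)\big].
\end{equation}
This applies to $-g$ and $n_\pm$. For a holomorphic function $F$ we write $\MM_F(r)=\max_{|z|\le r}\log^+|F(z)|$.

\begin{lemma}\label{lem:F}
For each $p\in\C_+$ there are an entire function $F_+^p$ and a holomorphic function $F_-^p$ on $\C\setminus\{0\}$ such that
\begin{equation}\label{eq:F}
|F_\pm^p|\le b_p\,(e^{\pm h/2}+2),\qquad e^{\pm h/2}\le b_p\,(|F_\pm^p|+2b_p)\qquad\text{on }\C\setminus\R .
\end{equation}
There is an absolute constant $C_0\ge10^4$ such that, for $0<\kappa\le3$ and $F=F_+^{i\kappa}$,
\begin{equation}\label{eq:T}
\MM_F(40\kappa)-\MM_F(10\kappa)\le T(\kappa):=C_0\Big(1+\frac\tau{\log(100/\kappa)}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\gamma=|g_0(p)g_1(p)|^{1/2}$. For nonreal $k$, the resolvent identity and Lemma \ref{lem:lax} give
\begin{align*}
|G(k)-G(p)|&\le|k-p|\,\norm{R(k)e_y}\,\norm{R_t(\bar p)e_x}\\
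&=|k-p|\Big(\frac{|\im g_0(k)|\,|\im g_1(p)|}{|\im k|\,\im p}\Big)^{1/2}.
\end{align*}
For $k\in\C_+$ this is at most $b_p(k)\gamma$, by \eqref{eq:pick}. As $G(\bar k)=\overline{G(k)}$, the choice $k=\bar p$ yields $|\im G(p)|\le\gamma$. Hence $|G-\re G(p)|\le2b_p\gamma$ off the real axis. Define
\[
F_\pm^p=\gamma^{-1}\big(\Gamma_\pm-G+\re G(p)\big).
\]
Then $F_+^p$ is entire by Lemma \ref{lem:causal}, and $F_-^p=F_+^p-E/\gamma$. By \eqref{eq:prod} and \eqref{eq:pick}, $|\Gamma_\pm|/\gamma$ lies between $b_p^{-1}e^{\pm h/2}$ and $b_pe^{\pm h/2}$. This proves \eqref{eq:F}.

For $p=i\kappa$ we have $\gamma\gtrsim\kappa$ and $|G(p)|\le1/\kappa$. Thus \eqref{eq:type} gives $\MM_F(1000)\lesssim\tau+\log(100/\kappa)$. Since $\MM_F(r)$ is nonnegative and convex in $\log r$,
\[
\frac{\MM_F(40\kappa)-\MM_F(10\kappa)}{\log4}\le\frac{\MM_F(1000)}{\log(100/\kappa)},
\]
and \eqref{eq:T} follows.
\end{proof}

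Note that $T$ is increasing, $T(\kappa)\le2T(\kappa/2)$, and $T\lesssim\tau$. We need three lemmas from function theory. The first will be used on two different scales.

\begin{lemma}\label{lem:oneside}
There is an absolute constant $a\ge1$ with the following property. Let $H$ be harmonic on $\C\setminus\R$ with $H(\bar z)=H(z)$, and let $F$ be holomorphic near the disc $|z|\le40$. Assume that, with $b=b_i$,
\[
|F|\le b\,(e^{H/2}+2),\qquad e^{H/2}\le b\,(|F|+2b)
\]
at the nonreal points of this disc, and that $\MM_F(40)\le\MM_F(10)+T$ for some $T\ge1$. Then there are a sign $\epsi$ and a number $N\ge T$ such that, for nonreal $z$ with $|z|\le10$ and $\delta=\min(1,|\im z|)$,
\begin{gather}
-CN\delta^{-a}\le\epsi H(z)\le CT\delta^{-a},\label{eq:one1}\\
\epsi H(z)\ge-1\quad\text{implies}\quad N\le CT\delta^{-a}.\label{eq:one2}
\end{gather}
\end{lemma}

\begin{proof}
It suffices to consider $z\in\C_+$. Put $A=\MM_F(40)$. Since $b\lesssim1/\im z$ on the disc, there is $C_1$ such that for each $\delta\in(0,1]$ the harmonic function
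\[
P_\delta=2A+C_1/\delta-H
\]
is positive on $\{|z|<40,\ \im z>\delta/2\}$. Any two points $z,z'$ of $\{|z|\le20,\ \im z\ge\delta\}$ are joined in this region by a Harnack chain of length $O(1+\log(1/\delta))$. Hence, for an absolute $a\ge1$,
\begin{equation}\label{eq:chain}
P_\delta(z)\lesssim\delta^{1-a}P_\delta(z').
\end{equation}
Let $C_2$ be a large absolute constant.

Assume first that $A\le C_2T$. Take $\epsi=+$ and $N=T+|H(i)|$. We have $H(z)\le CT/\delta$ and
\[
-H(z)\le P_\delta(z)\lesssim\delta^{1-a}P_\delta(i)\lesssim N\delta^{-a}.
\]
If $H(z)\ge-1$, then $P_\delta(z)\lesssim T/\delta$, and so $-H(i)\le P_\delta(i)\lesssim T\delta^{-a}$. Together with $H(i)\le CT$ this gives \eqref{eq:one2}.

Assume next that $A>C_2T$. The function $A-\log|F|$ is nonnegative and superharmonic, and it is at most $T$ at some point $z_0$ with $|z_0|\le10$. The mean value inequality on $|z-z_0|\le30$ shows that its integral over $|z|\le20$ is $O(T)$. Hence there is $z_1$ with $|z_1|\le20$, $\im z_1\ge1$, and $\log|F(z_1)|\ge A-CT$. If $C_2$ is large enough, it follows that $H(z_1)\ge2A-CT$. Thus $P_\delta(z_1)\lesssim T/\delta$, and \eqref{eq:chain} yields
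\[
2A-CT\delta^{-a}\le H(z)\le2A+C_1/\delta .
\]
Both assertions follow with $\epsi=-$ and $N=A$.
\end{proof}

The second lemma is a special case of a theorem of Domar \cite{Do}.

\begin{lemma}\label{lem:domar}
Let $V\ge0$ be continuous and subharmonic on $|z|\le2r$, and assume that $V(z)\le B\,(r/|\im z|)^{n}$ for some $B,n>0$. Then $V\le C_nB$ on $|z|\le r$.
\end{lemma}

\begin{proof}
We may take $r=B=1$. Suppose that $V(z_0)=\lambda$ is large and $|z_0|\le1$. The set where $V>\lambda/2$ lies in the strip $|\im z|<(2/\lambda)^{1/n}$. This strip covers at most a quarter of the disc with center $z_0$ and radius $10(2/\lambda)^{1/n}$. By the mean value inequality, the closed disc contains a point where $V\ge2\lambda$. We repeat the argument from that point. If $\lambda>C_n$, the radii add up to less than one, and $V$ is unbounded. This is a contradiction.
\end{proof}

The third lemma is a quantitative form of the one used by de Branges.

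\begin{lemma}\label{lem:two}
Let $V_\pm\ge0$ be continuous and subharmonic on $|z|\le r_0$, where $r_0\ge200$, and assume that $V_+V_-=0$ wherever $|\im z|\ge1$. Then
\[
\max_{|z|\le40}V_+\cdot\max_{|z|\le40}V_-\lesssim r_0^{-2}\max_{|z|\le r_0}V_+\cdot\max_{|z|\le r_0}V_- .
\]
\end{lemma}

\begin{proof}
Let $\Theta_\pm(r)$ be the angular measure of $\{V_\pm>0\}$ on the circle $|z|=r$, with the convention that $\Theta_\pm(r)=\infty$ if $V_\pm>0$ on the whole circle. The Carleman--Tsuji estimate for harmonic measure \cite[Theorem III.67 and its corollary]{Ts} gives
\[
\max_{|z|\le40}V_\pm\lesssim\exp\Big(-\pi\int_{80}^{r_0/2}\frac{dr}{r\,\Theta_\pm(r)}\Big)\max_{|z|\le r_0}V_\pm .
\]
The strip $|\im z|\le1$ occupies an angle of at most $2\pi/r$ on the circle. Thus either $\Theta_++\Theta_-\le2\pi(1+1/r)$, or one of the two is infinite and the other is at most $2\pi/r$. In both cases $\pi/\Theta_++\pi/\Theta_-\ge2-2/r$, and we multiply the two estimates.
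\end{proof}

We can now prove the main estimate for $h$.

\begin{proposition}\label{prop:key}
Let $p=s+i\eta$, $\kappa=|p|\in(0,3]$, and $T=T(\kappa)$, and assume that $\eta\ge\kappa/(2T)$.

\textup{(i)} If $|h(p)|\le1$, then $|\nabla h(p)|\lesssim T/\kappa$.

\noindent Assume in addition that $\eta\le2\kappa/T$, and let $k$ be nonreal with $|k-s|\le2\eta$.

\textup{(ii)} If $|h(p)|\le1$, then $e^{|h(k)|}\lesssim b_p(k)^4$.

\textup{(iii)} If $h(p)\ge-1$ and $\kappa\le3e^{-\tau}$, then $e^{-h(k)}\lesssim b_p(k)^4$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:F}, we may apply Lemma \ref{lem:oneside} to $h(\kappa z)$ and $F_+^{i\kappa}(\kappa z)$. We obtain $\epsi$ and $N\ge T$ such that, for $|k|\le10\kappa$ and $\delta=\min(1,|\im k|/\kappa)$,
\begin{equation}\label{eq:large}
-CN\delta^{-a}\le\epsi h(k)\le CT\delta^{-a},\qquad N\lesssim T\delta^{-a}\ \text{ if }\epsi h(k)\ge-1 .
\end{equation}
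Suppose that $|h(p)|\le1$. Then
\begin{equation}\label{eq:N}
N\lesssim T(\eta/\kappa)^{-a}.
\end{equation}
If $\eta\ge\kappa/2000$, we get $|h|\lesssim T$ on $|k-p|\le\eta/2$, and (i) follows. This case does not occur in (ii) and (iii), because $T\ge10^4$.

Assume from now on that $\eta<\kappa/2000$. Write $k=s+\eta z$, $F_\pm(z)=F_\pm^p(k)$, and $r_0=\kappa/(8\eta)$. Then $b_p(k)=b_i(z)=:b$. The disc $|z|\le2r_0$ corresponds to $|k-s|\le\kappa/4$ and does not contain $k=0$, so both $F_+$ and $F_-$ are holomorphic on it. Let $c_\pm=\max(\MM_{F_\pm}(10),\log1200)$ and define
\[
V_\pm(z)=\begin{cases}\big(\log|F_\pm(z)|-c_\pm-2\log(|z|/10)\big)^+,&|z|\ge10,\\ 0,&|z|\le10.\end{cases}
\]
These functions are continuous and subharmonic. If $V_\pm(z)>0$ and $|\im z|\ge1$, then $|F_\pm(z)|>12|z|^2\ge3b$, and \eqref{eq:F} forces $\pm h(k)>0$. In particular, $V_+V_-=0$ for $|\im z|\ge1$.

On $|z|\le2r_0$ we have $b\lesssim\kappa^2/(\eta|\im k|)\lesssim T/\delta$. By \eqref{eq:F},
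\begin{equation}\label{eq:logF}
V_\pm\le\log^+|F_\pm|\le\tfrac12(\pm h)^++\log(3b).
\end{equation}
Hence $V_\epsi\lesssim T\delta^{-a}$ and $V_{-\epsi}\lesssim N\delta^{-a}$. The first bound can be improved. At a point where $V_\epsi>0$ we have $\epsi h>0$ or $\delta\le\eta/\kappa$. In either case $N\lesssim T\delta^{-a}$, by \eqref{eq:large} or \eqref{eq:N}. Therefore $V_\epsi\lesssim(T^2/N)\delta^{-2a}$ on the whole disc. Lemma \ref{lem:domar} gives
\[
\max_{|z|\le r_0}V_\epsi\lesssim T^2/N,\qquad \max_{|z|\le r_0}V_{-\epsi}\lesssim N .
\]
By Lemma \ref{lem:two}, one of $V_+$ and $V_-$ is $O(T_1)$ on $|z|\le40$, where $T_1=T\eta/\kappa\ge\frac12$. For this sign,
\[
\MM_{F_\pm}(40)\le\MM_{F_\pm}(10)+CT_1 .
\]
We can thus apply Lemma \ref{lem:oneside} again, now to $H(z)=\pm h(s+\eta z)$ and $F_\pm$. Since $|H(i)|\le1$, \eqref{eq:one2} shows that the new number $N$ is $O(T_1)$. We conclude that
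\begin{equation}\label{eq:small}
|h(s+\eta z)|\lesssim T_1\min(1,|\im z|)^{-a},\qquad|z|\le10 .
\end{equation}
As $h$ is harmonic, $|\nabla h(p)|\lesssim T_1/\eta=T/\kappa$, which is (i).

In (ii) we have $T_1\le2$. By \eqref{eq:logF}, \eqref{eq:small}, and Lemma \ref{lem:domar}, both $F_+$ and $F_-$ are $O(1)$ on $|z|\le2$. The second inequality in \eqref{eq:F} gives the claim.

In (iii) we have $T\approx1$ and $\eta\approx\kappa$. If $\epsi=+$, then $h(p)\ge-1$ implies $N\lesssim1$. So for either sign \eqref{eq:large} yields $-h\le C\delta^{-a}$. By \eqref{eq:logF} and Lemma \ref{lem:domar}, $F_-$ is $O(1)$ on $|z|\le r_0$, and we use \eqref{eq:F} once more.
\end{proof}

\section{Lipschitz estimate for regular solutions}\label{sec:L2}

Fix $j\in\{1,2,3\}$ and put
\[
\fa_\pm=\partial_xD_j(k\Gamma_\pm^2),\qquad \fa_0=\partial_xD_j(2k\Gamma_+\Gamma_-),\qquad \fe=\fa_++\fa_--\fa_0 .
\]
The first three functions are holomorphic off $[-1,1]$, while $\fe=\partial_xD_j(kE^2)$ is holomorphic in $\C\setminus\{0\}$. Introduce the weights
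\[
w=|g|\,\big(|k|+|n_+|+|n_-|+\rho\big),\qquad \WW(k)=|k|^{-1}w(t,x,k)\,w(0,y,k).
\]
By \eqref{eq:prod} and \eqref{eq:pick},
\begin{equation}\label{eq:W}
|\fa_\pm|\lesssim\WW e^{\pm h},\qquad|\fa_0|\lesssim\WW,\qquad \WW(k)\le b_p(k)^5\,\WW(p).
\end{equation}

Fix nonnegative functions $f_0,f_1$ of norm one in $L^2(\R)$. For a kernel $K(x,y)$ we write
\[
[K]=\iint_{y\le\xi(x)}|K(x,y)|\,f_1(x)f_0(y)\,dx\,dy .
\]
The measure $\nu=\int\sigma_{t,x}f_1(x)^2dx+\int\sigma_{0,y}f_0(y)^2dy$ on $[-1,1]$ has mass two. Define
\[
\Lambda(k)=\frac{|k|}{d(k)}\int\frac{d\nu(\lambda)}{|k-\lambda|},\qquad \kappa_*=e^{-\tau}.
\]

\begin{lemma}\label{lem:schur}
\textup{(i)} For $k\notin[-1,1]$ and $c\in\R$ we have $[\WW(k)\one_{|h(k)-c|\le1}]\lesssim\Lambda(k)$.

\textup{(ii)} For nonreal $k$ with $|k|\le4\kappa_*$ we have $[\fa_+(k)]\lesssim\kappa_*|\im k|^{-2}$.
\end{lemma}

\begin{proof}
(i) Let $\vartheta=\log|\psi_-/\psi_+|$, so that $h=\vartheta(0,y)-\vartheta(t,x)$. At any time $s$, \eqref{eq:green} and \eqref{eq:glow} give
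\[
\int_{-\infty}^x\fn(\Psi_-)\le\frac{|kW|^2}{|\psi_+(s,x)|^2}\norm{R_s(k)e_x}^2\le\frac{|kW|}{d(k)}\,e^{\vartheta(s,x)} .
\]
We take the supremum over all $x$ with $\vartheta(s,x)\le c$ and argue symmetrically for $\Psi_+$. This yields
\[
e^{-c}\int_{\{\vartheta\le c\}}\fn(\Psi_-)\le\frac{|kW|}{d(k)},\qquad e^{c}\int_{\{\vartheta\ge c\}}\fn(\Psi_+)\le\frac{|kW|}{d(k)} .
\]
Since $|kg|=|\psi_+\psi_-|/|W|$, we have
\[
\frac{w^2}{|kg|}\lesssim\frac{e^{-\vartheta}\fn(\Psi_-)+e^{\vartheta}\fn(\Psi_+)}{|W|}.
\]
Thus the integral of $w^2/|kg|$ over any set of the form $A=\{|\vartheta-c|\le2\}$ is $O(|k|/d(k))$. By the Cauchy--Schwarz inequality,
\[
\Big(\int_Afw\Big)^2\lesssim\frac{|k|^2}{d(k)}\int_A|g|f^2 .
\]
The set $\{|h-c|\le1\}$ is covered by the products
\[
\{x:|\vartheta(t,x)-n|\le1\}\times\{y:|\vartheta(0,y)-n-c|\le2\},\qquad n\in\Z,
\]
and each of the two families has bounded overlap. Summing over $n$ we find
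\[
[\WW\one_{|h-c|\le1}]\lesssim\frac{|k|}{d(k)}\Big(\int|g_1|f_1^2\,dx+\int|g_0|f_0^2\,dy\Big)\le\Lambda(k).
\]

(ii) As $\Gamma_+$ is a function of $x$ times a function of $y$, we have $|\fa_+|\le4|k|\,|\partial_x\Gamma_+|\,|D_j\Gamma_+|$. By the Cauchy--Schwarz inequality, \eqref{eq:causal1}, and \eqref{eq:causal2},
\begin{align*}
[\fa_+]&\le4|k|\Big(\sup_y\int_{\xi(x)\ge y}|\partial_x\Gamma_+|^2dx\Big)^{1/2}\Big(\sup_x\int_{y\le\xi(x)}|D_j\Gamma_+|^2dy\Big)^{1/2}\\
&\lesssim\kappa_*\norm{e^{t(k-L)/4}R(k)}^2 .
\end{align*}
By \eqref{eq:duhamel}, the last norm is at most $|\im k|^{-1}+e^\tau\lesssim|\im k|^{-1}$.
\end{proof}

\begin{proposition}\label{prop:kernel}
Under the assumption \eqref{eq:normal}, the integral operators with kernels $|K_j|$, $j=1,2,3$, are bounded on $L^2(\R)$ with norm $O(\tau\log^3\tau)$.
\end{proposition}

\begin{proof}
The reflection $(x,u,k)\mapsto(-x,-u,-k)$ preserves \eqref{eq:2CH} and \eqref{eq:lax} and interchanges $\psi_+$ and $\psi_-$. It therefore suffices to treat the region $y\le\xi(x)$, that is, to prove that
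\[
\Big[\oint_{\partial Q}\fa_+\,dk\Big]\lesssim\tau\log^3\tau .
\]

\emph{The cutoff.} For $|s|\le2$ let $\eta(s)=r/T(r)$, where $r=\max(|s|,\kappa_*)$. This function has Lipschitz constant at most one. Define
\[
S=\{k\in Q:|\im k|\le\eta(\re k)\},\qquad \hat k=\re k+i\max\big(|\im k|,\eta(\re k)\big).
\]
Let $\chi_0\colon\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-1]$ and equal to $1$ on $[1,\infty)$. Set
\[
\chi(k)=\chi_0\big(2|\hat k|/\kappa_*-5\big)\,\chi_0\big(h(\hat k)\big),\qquad k\in Q .
\]
This is a Lipschitz function. It depends on $x$ and $y$, whereas $S$ does not. It vanishes unless $p=\hat k$ satisfies $|p|\ge2\kappa_*$. For such $p$ we have $\im p\ge|p|/(2T(|p|))$, and if $k\in S$ we also have $\im p\le2|p|/T(|p|)$. Hence Proposition \ref{prop:key} is applicable. By part (i),
\begin{equation}\label{eq:dchi}
|\bar\partial\chi(k)|\lesssim\frac{T(|p|)}{|p|}\,\one_{|p|\ge2\kappa_*}\one_{|h(p)|\le1}+\frac1{\kappa_*}\,\one_{2\kappa_*\le|p|\le3\kappa_*}\one_{h(p)\ge-1}.
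\end{equation}

We move the contour to $\partial S$ and write $\fa_+=(1-\chi)\fa_+-\chi\fa_-+\chi\fe+\chi\fa_0$. Stokes' formula, on $S$ for $\chi\fe$ and on $Q\setminus S$ for $\chi\fa_0$, gives
\begin{align*}
\oint_{\partial Q}\fa_+\,dk&=\oint_{\partial S}\big((1-\chi)\fa_+-\chi\fa_-\big)\,dk+2i\iint_S\fe\,\bar\partial\chi\,dA\\
&\quad+\oint_{\partial Q}\chi\fa_0\,dk-2i\iint_{Q\setminus S}\fa_0\,\bar\partial\chi\,dA\\
&=:I_1+I_2+I_3+I_4 .
\end{align*}

\emph{Preliminary bounds.} Below, $\kappa$ runs through the dyadic numbers in $[\kappa_*/2,2]$. By \eqref{eq:T},
\begin{equation}\label{eq:sumT}
\sum_\kappa T(\kappa)\lesssim\sum_{1\le n\le C\tau}\Big(1+\frac\tau n\Big)\lesssim\tau\log\tau .
\end{equation}
Since $d(k)\ge|\im k|$ and $\nu$ has mass two,
\begin{equation}\label{eq:intL}
\int_{|s|\le2\kappa}\ \sup_{\eta\le\eta'\le2\kappa}\Lambda(s+i\eta')\,ds\lesssim\frac\kappa\eta\log\frac{4\kappa}\eta,\qquad0<\eta\le2\kappa .
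\end{equation}
We apply this with $\eta\approx\kappa/T(\kappa)$ to the parts of $\partial S$ where $\kappa\le|\re k|\le2\kappa$. The part where $|\re k|\le\kappa_*$ and the two vertical ends contribute $O(1)$. Thus
\begin{equation}\label{eq:intS}
\int_{\partial S}\Lambda\,|dk|\lesssim\sum_\kappa T(\kappa)\log T(\kappa)\lesssim\tau\log^2\tau .
\end{equation}

If $p=\hat k$ and $|p|\le3\kappa_*$, then $\im p\approx\kappa_*$, because $T(\kappa_*)\approx1$. Hence $\Lambda(p)\lesssim1/\kappa_*$, and $h(p)\le C\tau$ by \eqref{eq:rough}. Using Lemma \ref{lem:schur} (i) for $O(\tau)$ values of $c$, we get
\begin{equation}\label{eq:inner}
[\WW(p)\one_{h(p)\ge-1}]\lesssim\tau/\kappa_*\qquad\text{for }|p|\le3\kappa_* .
\end{equation}

Finally, for $k\in\partial S\cup\partial Q$,
\begin{equation}\label{eq:ends}
h(\hat k)\le1\ \text{ implies }\ h(k)\le C,\qquad h(\hat k)\ge-1\ \text{ implies }\ h(k)\ge-C .
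\end{equation}
Indeed, $h(\hat k)=h(k)$ except on the vertical ends of $S$, which have length $O(1/\tau)$. By \eqref{eq:rough}, $C_3\tau-h$ is positive and harmonic on the discs $|k\mp2|<\frac12$ for some $C_3$. By Harnack's inequality, the ratio of its values at $k$ and $\hat k$ is $e^{O(1/\tau)}$, and \eqref{eq:ends} follows.

\emph{The terms $I_1$ and $I_3$.} By \eqref{eq:W} and \eqref{eq:ends}, the integrand of $I_1$ is bounded by
\[
C\,\WW e^{-|h|}+|\fa_+|\,\one_{|\hat k|\le3\kappa_*}.
\]
Lemma \ref{lem:schur} (i), summed over $c\in\Z$, gives $[\WW e^{-|h|}]\lesssim\Lambda$. The second term contributes $O(1)$ by Lemma \ref{lem:schur} (ii). Hence $[I_1]\lesssim\tau\log^2\tau$ by \eqref{eq:intS}.

On $\partial Q$ we have $\Lambda\lesssim1$, and $-C\le h\le C\tau$ wherever $\chi\ne0$. Hence $[I_3]\lesssim\tau$.

\emph{The term $I_2$.} Let $k\in S$ and $p=\hat k=s+i\eta$, with $|p|\ge2\kappa_*$. We apply Cauchy's formula to $\fe(\zeta)((\zeta-s)^2-4\eta^2)^9$ on the circle $|\zeta-s|=2\eta$. On this circle $|(\zeta-s)^2-4\eta^2|=4\eta|\im\zeta|$ and $b_p(\zeta)\approx\eta/|\im\zeta|$. It follows that
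\[
|\fe(k)|\lesssim\frac1\eta\int_{|\zeta-s|=2\eta}|\fe(\zeta)|\,b_p(\zeta)^{-9}\,|d\zeta| .
\]
If $|h(p)|\le1$, then \eqref{eq:W} and Proposition \ref{prop:key} (ii) show that $|\fe(k)|\lesssim\WW(p)$. The vertical section of $S$ through $k$ has length $2\eta\approx|p|/T(|p|)$. So the first term in \eqref{eq:dchi} contributes at most $C\int_{\partial S}\Lambda\,|dk|$ to $[I_2]$.

If $|p|\le3\kappa_*$ and $h(p)\ge-1$, we use Proposition \ref{prop:key} (iii) for $\fa_-$ and obtain
\[
|\fe(k)|\lesssim\WW(p)+\frac1\eta\int_{|\zeta-s|=2\eta}|\fa_+(\zeta)|\,b_p(\zeta)^{-9}\,|d\zeta| .
\]
By \eqref{eq:inner} and Lemma \ref{lem:schur} (ii), $[\fe(k)\one_{h(p)\ge-1}]\lesssim\tau/\kappa_*$. The points $k$ in question fill an area $O(\kappa_*^2)$, so the second term in \eqref{eq:dchi} contributes $O(\tau)$. Altogether $[I_2]\lesssim\tau\log^2\tau$.

\emph{The term $I_4$.} On $Q\setminus S$ the point $\hat k$ is $k$ or $\bar k$. The second term in \eqref{eq:dchi} contributes $O(\tau)$ by \eqref{eq:inner}. For the first term we split the domain into the annuli $\kappa\le|k|\le2\kappa$. By Lemma \ref{lem:schur} (i), \eqref{eq:intL}, and \eqref{eq:sumT}, its contribution is at most a constant times
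\[
\sum_\kappa\frac{T(\kappa)}\kappa\int_{\kappa/(4T(\kappa))}^{2\kappa}\frac\kappa\eta\log\frac{4\kappa}\eta\,d\eta\lesssim\sum_\kappa T(\kappa)\log^2T(\kappa)\lesssim\tau\log^3\tau .
\]
This completes the proof.
\end{proof}

We now drop the normalization \eqref{eq:normal}.

\begin{theorem}\label{th:reg}
Let $(u,\rho)$ and $(\tilde u,\tilde\rho)$ be regular solutions of \eqref{eq:2CH} with $M(u_0,\rho_0)\le M$ and $M(\tilde u_0,\tilde\rho_0)\le M$. Then, for all $t\in\R$,
\[
\norm{u(t)-\tilde u(t)}_{L^2(\X)}\lesssim\omega(Mt)\big(\norm{u_0-\tilde u_0}_{H^1(\X)}+\norm{\rho_0-\tilde\rho_0}_{L^2(\X)}\big).
\]
\end{theorem}

\begin{proof}
We may assume that the right-hand side is finite. The data on the segment which joins $(u_0,\rho_0)$ to $(\tilde u_0,\tilde\rho_0)$ are then regular with a common $\rho_\infty$, and they obey the same bound $M$. By Lemma \ref{lem:lax}, scaling with $\lambda=1/(CM)$ achieves \eqref{eq:normal} along the whole segment and replaces $t$ by $CMt$. Thus $\tau\log^3\tau\lesssim\omega(Mt)$. On the line, Propositions \ref{prop:formula} and \ref{prop:kernel} give
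\begin{equation}\label{eq:lin}
\norm{v(t)}_{L^2(\X)}\lesssim\omega(Mt)\big(\norm{v_0}_{H^1(\X)}+\norm{\dot\rho_0}_{L^2(\X)}\big).
\end{equation}

On the circle, translation by $\ell$ multiplies $\psi_\pm$ by constants and preserves $W$. Hence $K_j(x+\ell,y+\ell)=K_j(x,y)$. Let $B$ be the operator norm of $|K_j|$ on $L^2(\R)$. For $\ell$-periodic $f\ge0$, $r>0$, and a positive integer $n$ we get
\[
n\int_0^\ell\Big(\int_{|y-x|\le r}|K_j(x,y)|f(y)\,dy\Big)^2dx\le B^2\int_{-r}^{n\ell+r}f^2\,dy .
\]
We divide by $n$, let $n\to\infty$, and then let $r\to\infty$. It follows that $|K_j|$ has norm at most $B$ on $L^2(\R/\ell\Z)$, so \eqref{eq:lin} holds in this case too. It remains to integrate \eqref{eq:lin} along the segment.
\end{proof}

\section{From regular to conservative solutions}

We can now state and prove the main theorem.

\begin{theorem}\label{th:main}
There is an absolute constant $C$ with the following property. Let $\X=\R$ or $\X=\R/\ell\Z$, and let $u_0,\tilde u_0\in H^1(\X)$ have $H^1$ norm at most $M$ on every interval of length one. Let $u$ and $\tilde u$ be the conservative solutions of \eqref{eq:CH} with these initial values and with absolutely continuous initial energy measures. Then
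\[
\norm{u(t)-\tilde u(t)}_{L^2(\X)}\le C\,\omega(Mt)\,\norm{u_0-\tilde u_0}_{H^1(\X)}\qquad\text{for all }t\in\R,
\]
where $\omega$ is given by \eqref{eq:omega}.
\end{theorem}

\begin{proof}
Let $u_0^n$ and $\tilde u_0^n$ be the convolutions of the data with the same sequence of nonnegative mollifiers. Convolution increases neither $M$ nor the $H^1$ distance. Theorem \ref{th:reg}, applied to the regular data $(u_0^n,1/n)$ and $(\tilde u_0^n,1/n)$, gives
\[
\norm{u^n(t)-\tilde u^n(t)}_{L^2(\X)}\le C\,\omega\big((M+\tfrac1n)t\big)\,\norm{u_0-\tilde u_0}_{H^1(\X)} .
\]
The result follows from Theorem \ref{th:known} (ii) and Fatou's lemma.
\end{proof}

\begin{remark}\label{rem:sharp}\rm
Linear growth cannot be avoided. Let $\varphi(x)=e^{-|x|}$ on the line, and let $\varphi(x)=\cosh(x-\ell/2)/\cosh(\ell/2)$ for $0\le x\le\ell$ on the circle. The peakons $u^c(t,x)=c\varphi(x-ct)$ are conservative solutions, and
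\[
\lim_{c\to1}\frac{\norm{u^c(t)-u^1(t)}_{L^2}}{\norm{u^c(0)-u^1(0)}_{H^1}}=\frac{\norm{\varphi-t\varphi'}_{L^2}}{\norm\varphi_{H^1}}\ge\frac{\norm{\varphi'}_{L^2}}{\norm\varphi_{H^1}}\,|t| .
\]
\end{remark}

\begin{remark}\rm
The theorem gives a long-time error bound for multipeakon approximations. Let $\ell=1$ and $u_0\in H^2(\X)$, and let $u_0^N$ be the orthogonal projection of $u_0$ in $H^1(\X)$ onto the span of the peakons $\varphi(\cdot-n/N)$, $1\le n\le N$. The error $f=u_0-u_0^N$ vanishes at the points $n/N$, so
\[
\norm f_{H^1}^2=\int_0^1(u_0-u_0'')f\,dx\lesssim N^{-1}\norm{u_0}_{H^2}\norm f_{H^1}.
\]
The corresponding conservative solutions therefore satisfy
\[
\norm{u(t)-u^N(t)}_{L^2}\lesssim N^{-1}\omega\big(\norm{u_0}_{H^1}t\big)\norm{u_0}_{H^2}.
\]
This tends to zero as long as $|t|=o(N/\log^3N)$.
\end{remark}

\section{A metric on $\D$ and its topology}

Let $\X=\R/\Z$. As in \cite{GHR}, $\D$ is the set of pairs $(u,\mu)$, where $u\in H^1(\X)$ and $\mu$ is a finite positive measure on $\X$ with absolutely continuous part $(u^2+u_x^2)\,dx$. The conservative flow $T_t$ of \cite{GHR} is reversible and extends to a group on $\D$. It preserves $\mu(\X)$, and along each trajectory the measure is absolutely continuous at almost every time. We write $(u(s),\mu(s))=T_s(u,\mu)$.

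\begin{definition}
For $(u,\mu),(\tilde u,\tilde\mu)\in\D$ we define
\[
d_*\big((u,\mu),(\tilde u,\tilde\mu)\big)=\big|\mu(\X)^{1/2}-\tilde\mu(\X)^{1/2}\big|+\sup_{s\in\R}\frac{\norm{u(s)-\tilde u(s)}_{L^2}}{\omega(s)} .
\]
\end{definition}

A definition of this kind always yields a Lipschitz estimate. What makes it useful is the upper bound in \eqref{eq:sandwich} below, which rests on Theorem \ref{th:main}.

\begin{theorem}\label{th:metric}
The function $d_*$ is a metric on $\D$. For all $t\in\R$ and all pairs of elements of $\D$,
\begin{equation}\label{eq:lip}
d_*\big(T_t(u,\mu),T_t(\tilde u,\tilde\mu)\big)\le\omega(t)\,d_*\big((u,\mu),(\tilde u,\tilde\mu)\big).
\end{equation}
If $\mu$ and $\tilde\mu$ are absolutely continuous and have mass at most $M$, then
\begin{equation}\label{eq:sandwich}
\norm{u-\tilde u}_{L^2}\le d_*\big((u,\mu),(\tilde u,\tilde\mu)\big)\le C\,\omega(M^{1/2})\,\norm{u-\tilde u}_{H^1}.
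\end{equation}
No metric with the property \eqref{eq:sandwich} satisfies \eqref{eq:lip} with a factor $o(|t|)$ in place of $\omega(t)$.
\end{theorem}

\begin{proof}
The supremum is finite by conservation of energy. Symmetry and the triangle inequality are clear. If the distance is zero, then $u(s)=\tilde u(s)$ for all $s$. At a time when both measures are absolutely continuous the two states coincide, and by the group property they coincide at time zero.

The estimate \eqref{eq:lip} follows from $\omega(s+t)\le\omega(s)\omega(t)$. For the lower bound in \eqref{eq:sandwich} we take $s=0$. The upper bound follows from Theorem \ref{th:main}, the inequality $\omega(\lambda s)\le\omega(\lambda)\omega(s)$, and $\mu(\X)^{1/2}=\norm u_{H^1}$. The last assertion is a consequence of Remark \ref{rem:sharp}.
\end{proof}

Let $\D^M$ be the subset of $\D$ where $\mu(\X)\le M$, and let $d_{\D^M}$ be the metric constructed on it in \cite{GHR}.

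\begin{proposition}\label{prop:top}
The metrics $d_*$ and $d_{\D^M}$ define the same topology on $\D^M$.
\end{proposition}

\begin{proof}
Suppose that $(u_n,\mu_n)\to(u,\mu)$ with respect to $d_{\D^M}$, and let $s_0>0$. By \cite[Theorem 5.9 and Lemma 4.6]{GHR}, the energies converge, and the Lagrangian positions and velocities converge uniformly for $|s|\le s_0$. The functions $u(s)$ are uniformly H\"older continuous, so $u_n\to u$ uniformly on $[-s_0,s_0]\times\X$. For $|s|>s_0$ the quotient in the definition of $d_*$ is at most $2M^{1/2}/\omega(s_0)$. As $s_0$ is arbitrary, the sequence converges with respect to $d_*$.

Conversely, suppose that it converges with respect to $d_*$. Choose $s$ such that $\mu(s)$ and all $\mu_n(s)$ are absolutely continuous. Then $u_n(s)\to u(s)$ in $L^2$ and
\[
\norm{u_n(s)}_{H^1}^2=\mu_n(\X)\to\mu(\X)=\norm{u(s)}_{H^1}^2 .
\]
Hence $u_n(s)\to u(s)$ in $H^1$. The proof of \cite[Proposition 6.1]{GHR} shows that the Lagrangian representatives then converge in norm, and this norm dominates $d_{\D^M}$. Since $T_{-s}$ is continuous with respect to $d_{\D^M}$, the claim follows.
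\end{proof}

\end{document}
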